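\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Periods and motives of Fano fourfolds of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

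\begin{document}

\begin{abstract}
We prove the Tate conjecture, and the Mumford--Tate conjecture in middle degree, for every Fano fourfold of K3 type in characteristic zero. When the anticanonical bundle is very ample, we also show that the connected monodromy group is a full special orthogonal group and that the Andr\'e motive is abelian. No classification is used. The results come from a theorem on the periods of arbitrary Fano fourfolds, obtained by deforming the fourfold while the periods of an anticanonical threefold stay fixed.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study all Fano fourfolds of K3 type at once. These are the smooth complex Fano fourfolds with $h^{3,1}=1$, called FK3 for short, and the cubic fourfold is their prototype. Bernardara, Fatighenti, Manivel and Tanturri \cite{BFMT} found $64$ families of them in products of flag manifolds. For all but four, they traced the K3 structure back to a cubic fourfold, a Gushel--Mukai fourfold or a K3 surface. This raises a general question: does the single condition $h^{3,1}=1$ force a Fano fourfold to behave like a K3 surface? Fano fourfolds are not classified, so the question cannot be settled by inspection.

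We address it for periods, Galois representations and Andr\'e motives. Every FK3 satisfies the Tate conjecture, and the Mumford--Tate conjecture in degree four. If $-K_X$ is very ample, the K3 structure of $X$ moves in moduli, its connected monodromy group is as large as possible, and it is cut out motivically from an abelian variety.

The main obstacle is to show that the K3 structure moves at all. For surfaces with $p_g=1$ this is the hypothesis of Moonen's theorem \cite{Mo}, and it is checked there family by family. For Fano fourfolds there is a uniform reason. Let $D\subset X$ be an anticanonical divisor. The space
\[
H^{3,1}(X)=H^1(X,T_X(-D))
\]
parametrizes the first order deformations of $X$ that leave $D$ unchanged. If $X$ is a cubic, these are given by the pencil of cubics through $D$, as studied in \cite{CT}. In general we integrate them to an algebraic family. Along this family, $H^4(X\setminus D)$ is an extension of a constant Hodge structure by a part of $H^4(X)$. We show that the extension does not split, and that its class is supported on the local system generated by $H^{3,1}$ and $H^{1,3}$. Since the class is rational, this local system is defined over $\Q$. The argument works for every value of $h^{3,1}$.

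Deformations with a fixed anticanonical divisor were considered for Fano threefolds by Beauville \cite{Be}, and the mixed Hodge structure of the complement is studied in that setting in \cite{AGG}. To pass from moving periods to motives and Galois representations, we follow the strategy of Deligne \cite{DeK3}, Andr\'e \cite{AnK3} and Moonen \cite{Mo}.

The results are stated in Section~\ref{sec:results}, and the tools are collected in Section~\ref{sec:tools}. Section~\ref{sec:CY} proves the theorem on periods. Sections~\ref{sec:mono} and~\ref{sec:abelian} apply it to the monodromy and the motives of FK3. Section~\ref{sec:constant} treats the part of the cohomology that does not move.

\section{Context and results}\label{sec:results}

\subsection{The K3 structure and its deformations}
Let $X$ be a Fano fourfold, always assumed smooth and complex. Its cohomology in degrees $2$ and $6$ is algebraic, and so are its Hodge classes of degree $4$ \cite{CM}. We write $T(X)\subset H^4(X,\Q)$ for the orthogonal of the Hodge classes under the intersection form $q$. If $X$ is an FK3, then $T(X)$ is an irreducible Hodge structure of K3 type.

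The deformations of $X$ are unobstructed. We identify the cohomology of a small deformation $X_b$ with that of $X$.

\begin{definition}
Let $V\subset H^4(X,\Q)$ be the orthogonal of the classes that are Hodge on every small deformation $X_b$, and put $m=\dim V$. Let $S\subset V_\C$ be the span of the spaces $H^{3,1}(X_b)$.
\end{definition}

Thus $T(X)\subset V$, and $V=T(X_b)$ for very general $b$. We denote by $M\subset\SO(V)$ the connected algebraic monodromy group of a complete family containing $X$ (see \S\ref{sub:families}).

\subsection{The conjectures and the known cases}
Choose a model of $X$ over a finitely generated field, and a prime $\ell$. Let $G_\ell$ be the identity component of the Zariski closure of the Galois group acting on $H^4(X,\Q_\ell(2))$. It does not depend on the model, and its invariants are the \emph{Tate classes}. The \emph{Tate conjecture} says that $G_\ell$ is reductive and that algebraic classes span the Tate classes. The \emph{Mumford--Tate conjecture} says that $G_\ell=\Hg\otimes\Q_\ell$, where $\Hg$ is the Mumford--Tate group of $H^4(X,\Q(2))$.

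Both are known for cubic fourfolds \cite{AnK3} and for Gushel--Mukai fourfolds \cite{FM}. In degree two they are known for K3 surfaces \cite{AnK3}, and for varieties with $h^{2,0}=1$ that lie in a family with nonconstant periods \cite{Mo}. Chow rings of some of the fourfolds of \cite{BFMT} are studied in \cite{BL}. Each of these results needs information on a particular family. As for monodromy, it is pointed out in \cite{BFGMP} that little is known for Fano fourfolds that are not hyperplane sections of a smooth fivefold.

\subsection{Results}
The first statement puts no condition on the Hodge numbers.

\begin{thm}\label{thm:span}
For every Fano fourfold $X$ we have $S+\overline S=V_\C$. If $-K_X$ is very ample, then $S=V_\C$.
\end{thm}

The analogous statement is false for arbitrary families. It fails for a constant family of K3 surfaces of Picard number less than $20$, and for a family of K3 surfaces with real multiplication.

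\begin{thm}\label{thm:mono}
Let $X$ be a Fano fourfold of K3 type.
\begin{enumerate}
\item If $m\ge3$, the period map is not constant, and the deformations with $T(X_b)\ne V$ are dense.
\item For very general $b$, the Hodge endomorphisms of $T(X_b)$ form either $\Q$ or an imaginary quadratic field.
\item If $-K_X$ is very ample, then $m\ge3$ and $M=\SO(V)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main}
Let $X$ be a Fano fourfold of K3 type.
\begin{enumerate}
\item The Tate and Mumford--Tate conjectures hold for $H^4(X)$ and every $\ell$.
\item Suppose that $m\ge3$, as is the case if $-K_X$ is very ample or $\dim T(X)\ge3$. Then the Kuga--Satake correspondence of $X$ is motivated and the Andr\'e motive of $X$ is abelian. In particular, Hodge classes on all powers of $X$ are absolute Hodge.
\item If $m\ge3$ and $\dim T(X)\le21$, there is a projective hyperk\"ahler manifold $Y$ of K3$^{[n]}$ type such that $T(X)(1)$ is isomorphic, as an Andr\'e motive, to the transcendental part of $H^2(Y)$.
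\end{enumerate}
\end{thm}

Ample line bundles on products of flag manifolds are very ample. So the statements about very ample $-K_X$ cover every fourfold satisfying the working hypothesis of \cite{BFMT}, whether or not it occurs in their list. For arbitrary $h^{3,1}$ we obtain the following.

\begin{corollary}\label{cor:generic}
In every deformation family of Fano fourfolds, the Tate classes of a very general member are spanned by algebraic classes. This applies in particular to every Fano fourfold $X$ with $H^1(X,T_X)=0$. If such an $X$ has very ample anticanonical bundle, then $h^{3,1}(X)=0$.
\end{corollary}

\subsection{What remains open?}
We do not construct a K3 category, and we do not prove the bound $m\le22$ that the examples suggest. We know no FK3 for which an imaginary quadratic field occurs in Theorem~\ref{thm:mono}(2). We exclude this case, which includes $m=2$, only when $-K_X$ is very ample.

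\section{A few tools}\label{sec:tools}

\subsection{Complete families}\label{sub:families}
A \emph{complete family} is a smooth projective family $f\colon\cX\to B$ of Fano fourfolds, over a smooth connected quasi-projective base, whose Kodaira--Spencer maps are all surjective. Every Fano fourfold lies in one. Indeed, for a pluri-anticanonical embedding $X\subset\mathbb P^N$ we have $H^1(T_{\mathbb P^N}|_X)=H^2(T_X)=0$, so an open subset of the Hilbert scheme will do.

By analytic continuation, $V$ and $S$ are fibres of local systems $\bV$ and $\bS\subset\bV_\C$ on $B$. The first is a polarized variation of Hodge structure, and $R^4f_*\Q=\bV\oplus\bV^\perp$. The second contains $F^3\bV=H^{3,1}$ at every point. A very general fibre of $\bV$ has no nonzero Hodge class, so every nonzero quotient variation of $\bV$ has $F^3\neq0$. After a finite \'etale base change, we assume that the Zariski closure of the monodromy group of $R^4f_*\Q$ is connected.

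\subsection{Anticanonical divisors}
A Fano fourfold need not have a smooth anticanonical divisor, but the following is enough for us.

\begin{thm}[Kawamata \cite{Ka}, H\"oring--Voisin \cite{HV}]\label{thm:elephant}
On a Fano fourfold, $|-K_X|$ is nonempty and its general member has at most isolated canonical singularities.
\end{thm}

\subsection{Variations of Hodge structure}
Over a smooth connected algebraic base, we use the following facts. All variations have an underlying integral structure.

\begin{enumerate}
\item[(H1)] The local system of a polarizable variation is semisimple \cite{De}. Its connected algebraic monodromy group is a normal subgroup of the derived Mumford--Tate group of a very general fibre \cite{AnFix}.
\item[(H2)] The global flat sections of an admissible variation of mixed Hodge structure form a constant subvariation \cite{SZ}. (The case of a general base follows from that of curves.) Geometric variations are admissible, as are their tensor constructions and quotients.
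\item[(H3)] For a polarized variation of weight zero, consider the space of pairs consisting of a point of the base and an integral Hodge class at that point. Each connected component of this space is an algebraic variety, finite over the base \cite{CDK}.
\end{enumerate}

We write $R$ for the endomorphism algebra of the local system $\bV$ on $B$. By (H2), it is a sub-Hodge structure of $\End(V_b)$, and this Hodge structure does not depend on $b$.

\subsection{Motives}
We use the semisimple Tannakian category of Andr\'e motives \cite{AnMot}. A motive is \emph{abelian} if it lies in the Tannakian subcategory generated by abelian varieties. The following facts are proved in \cite{AnMot}.

\begin{enumerate}
\item[(M1)] Motivated classes are absolute Hodge classes and Tate classes. Hodge classes on abelian motives are motivated.
\item[(M2)] In a smooth projective family over a connected base, a global flat class that is motivated at one point is motivated at every point.
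\end{enumerate}

Suppose that $h^{3,1}=1$. After a further finite \'etale base change, the Kuga--Satake construction \cite{DeK3} gives a projective abelian scheme $g\colon A\to B$. We use the full Clifford algebra of $V$ as $H^1(A_b,\Q)$. Left multiplication then defines a morphism of variations
\[
\kappa\colon\bV(2)\longrightarrow\End(R^1g_*\Q),
\]
and antisymmetrized products of the $\kappa(v)$ embed $\bigwedge^\bullet(\bV(2))$ in $\End(R^1g_*\Q)$.

\subsection{Galois representations}
For an abelian variety over a finitely generated field of characteristic zero, $H^1$ is a semisimple Galois module, and its Galois endomorphisms are spanned by endomorphisms of the variety \cite{FW}.

Such a field embeds in a finite extension of $\Q_\ell$. Over that extension, the $\ell$-adic cohomology of a smooth projective variety has a functorial Hodge--Tate decomposition, whose pieces are the groups $H^j(\Omega^i)$ \cite{Fa}.

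Finally, $V$ is cut out of $H^4(X)$ by an algebraic cycle, since $V^\perp$ is algebraic. So the results of \cite[\S2]{Mo}, which rest on \cite[Theorem 3.18]{Pi}, apply to it and give the following.

\begin{thm}[Pink, Moonen]\label{thm:pink}
Let $X$ be an FK3 for which $G_\ell$ is reductive. Over $\overline\Q_\ell$ there is an orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_r$ with $G_\ell=G_1\times\dots\times G_r$, where $G_i$ acts on $V_i$ only. Each $G_i$ is either $\SO(V_i)$, or $\GL(U_i)$ for a decomposition $V_i=U_i\oplus U_i^\vee$ into isotropic subspaces.
\end{thm}

\section{Fano fourfolds around a Calabi--Yau threefold}\label{sec:CY}

In this section we prove Theorem~\ref{thm:span}. We fix a complete family $f\colon\cX\to B$, with $h^{3,1}$ arbitrary.

\subsection{The complement of an anticanonical divisor}
By Kodaira vanishing, the spaces $H^0(X_b,-K_{X_b})$ form a vector bundle on $B$. Let $P$ be its total space. To a point $p=(b,s)$ with $s\ne0$ we attach
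\[
X=X_b,\qquad D=\{s=0\},\qquad U=X\setminus D,\qquad \Omega=1/s\in H^0(X,K_X+D).
\]
By Theorem~\ref{thm:elephant} and resolution of singularities, there is a dense Zariski open set $P^\circ\subset P$, stable under rescaling $s$, over which $D$ has at most isolated canonical singularities and the pairs $(X,D)$ have a simultaneous log resolution. The groups $H^4(U,\Q)$ form an admissible variation of mixed Hodge structure $\bH$ on $P^\circ$. Its weights are at least $4$, and $W_4$ is the image of $H^4(X,\Q)$ \cite{De}.

\begin{lemma}\label{lem:basic}
The kernel of $H^4(X,\Q)\to H^4(U,\Q)$ lies in $V^\perp$. The space $F^4H^4(U,\C)$ is the line spanned by $\Omega$. This line lies in $W_5$ and not in $W_4$.
\end{lemma}

\begin{proof}
Let $\pi\colon\widetilde X\to X$ be a log resolution, $\widetilde D$ the reduced preimage of $D$, and $D'$ the strict transform. The kernel is the Gysin image of $H^2(D',\Q)$ \cite{De}. Canonical singularities are rational, and $H^2(\cO_X)=H^3(K_X)=0$, so $H^2(\cO_{D'})=H^2(\cO_D)=0$. The kernels therefore form a local system of Hodge classes on $P^\circ$. As $P^\circ\to B$ is open, they lie in $\bV^\perp$.

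We have $F^4=H^0(K_{\widetilde X}+\widetilde D)\subset H^0(K_X+D)=\C\Omega$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(X,D)$ is purely log terminal. Its discrepancies are integers, so the only pole of $\pi^*\Omega$ is a simple pole along $D'$. Hence $F^4=\C\Omega$, and this class comes from $H^4(\widetilde X\setminus D')$, which has weights at most $5$. Finally, $F^4W_4=0$ because $h^{4,0}(X)=0$.
\end{proof}

The next lemma is where the completeness of the family is used.

\begin{lemma}\label{lem:big}
For $p\in P^\circ$, the Gauss--Manin derivative $\nabla\Omega\colon T_pP^\circ\to H^4(U,\C)$ has image $F^3H^4(U,\C)$.
\end{lemma}

\begin{proof}
The image lies in $F^3$ by Griffiths transversality. For the converse, consider the complex
\[
\cK=\bigl[\Omega^3_X(D)\xrightarrow{\ d\ }\Omega^4_X(2D)\bigr]
\]
in degrees $3$ and $4$. Restriction to $U$ gives a map $H^4(X,\cK)\to H^4(U,\C)$.

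We first check that its image contains $F^3$. Put $X'=X\setminus\Sing D$, and choose $\pi$ to be an isomorphism over $X'$. A class in $F^3$ comes from $H^4(\widetilde X,\Omega^{\ge3}(\log\widetilde D))$, and hence from $H^4(X',\cK)$. Removing a finite set from $X$ does not change $H^0$ or $H^1$ of a vector bundle. By the five lemma, $H^4(X',\cK)=H^4(X,\cK)$, as required.

The maps $\theta\mapsto\iota_\theta\Omega$ and $t\mapsto-(t/s)\Omega$ identify the two terms of $\cK$ with $T_X$ and $\cO_X(-K_X)$. Since $d\iota_\theta\Omega=-(\mathcal L_\theta s/s)\Omega$, the differential becomes the Lie derivative $\theta\mapsto\mathcal L_\theta s$. Given $v\in T_pP$, lift it to vector fields $v_i$ on the total space of the family, over the members of an affine cover of $X$. Then $(v_i-v_j,\mathcal L_{v_i}s)$ is a \v Cech cocycle, and defines a class $\rho(v)\in H^4(X,\cK)$. In the exact sequence
\[
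H^0(X,-K_X)\longrightarrow H^4(X,\cK)\longrightarrow H^1(X,T_X),
\]
the first arrow is the restriction of $\rho$ to the fibre of $P\to B$. The second sends $\rho(v)$ to the Kodaira--Spencer class of $v$. Since the family is complete, $\rho$ is surjective.

The image of $\rho(v)$ in $H^4(U,\C)$ is represented by $(\iota_{v_i-v_j}\Omega,\mathcal L_{v_i}\Omega)$. This is the Katz--Oda cocycle for $\nabla_v\Omega$ \cite{KO}.
\end{proof}

Since $W_5$ is flat and contains $\Omega$, Lemma~\ref{lem:big} gives $F^3\subset W_5$. A Hodge structure of weight at least $6$ with $F^3=0$ is zero, so $W_5\bH=\bH$. Let $\bE$ be the quotient of $\bH$ by the image of $\bV^\perp$. By Lemma~\ref{lem:basic} we get an exact sequence of variations on $P^\circ$,
\begin{equation}\label{eq:ext}
0\longrightarrow\bV\longrightarrow\bE\longrightarrow\bL\longrightarrow0.
\end{equation}
Here $\bL=\bH/W_4$ is pure of weight $5$, and we fix a polarization on it. Its fibres satisfy
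\[
F^4L=\C\Omega,\qquad F^2L=(F^4L)^\perp,\qquad F^1L=L_\C=F^3L\oplus\overline{F^3L}.
\]
When $D$ is smooth, the residue identifies $L(1)$ with the vanishing cohomology of $D$.

\subsection{Fixing the periods of the threefold}
We use the same letter for a local system and its pullbacks.

\begin{proposition}\label{prop:leaf}
Let $p\in P^\circ$ and $L=L_p$. There is a smooth connected algebraic variety $Z$, with a morphism $Z\to P^\circ$ whose image contains $p$, on which $\bL$ is the constant variation with fibre $L$. The class
\[
\nu\colon L\longrightarrow H^1(Z,\bV)
\]
of the extension \eqref{eq:ext} on $Z$ has the following properties.
\begin{enumerate}
\item The image of $\nu(F^3L)$ in $H^1(Z,\bV_\C/\bS)$ is zero.
\item For every nonzero quotient variation $\bV'$ of $\bV$ on $B$, the induced map $L\to H^1(Z,\bV')$ is nonzero.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with a local analysis, valid at any point of $P^\circ$. Trivialize the local systems on a small ball $\Delta$ around $p$. Then $\Omega$ defines holomorphic maps
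\[
\psi\colon\Delta\to E_\C/S,\qquad\varphi\colon\Delta\to E_\C/V_\C=L_\C.
\]
By Lemma~\ref{lem:big}, the image of $d\psi$ is $(F^3E+S)/S$ and the image of $d\varphi$ is $F^3L$. The projection from the first space to the second is an isomorphism, because $F^3E\cap V_\C=F^3V\subset S$. So $d\psi$ and $d\varphi$ have constant rank and the same kernel.

By the constant rank theorem, after shrinking $\Delta$, both maps factor as one and the same submersion followed by an embedding. Hence the subspaces $(F^3E+S)/S$ and $F^3L$ are constant on the fibres of $\varphi$. So are $F^4L=\C\varphi$ and its orthogonal $F^2L$. Rescaling $s$ rescales $\varphi$ and changes none of these subspaces. It follows that, near $p$, the fibre of the period map of $\bL$ is $\varphi^{-1}(\C\varphi(p))$, and that it is swept out by rescaling the fibre of $\varphi$. Since $\varphi(p)\neq0$, it is smooth. Its tangent space contains $\ker d\varphi$, and $(F^3E+S)/S$ is constant on it.

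Now apply (H3) to the variation $\Hom(L,\bL)$. Let $Z$ be the reduced connected component containing $(p,\mathrm{id})$. At each point of $Z$, the Hodge class is an isomorphism obtained by parallel transport. Thus $\bL$ is constant on $Z$, and $Z$ is locally identified with a fibre of the period map. In particular it is smooth.

On $Z$, the subbundle $(F^3\bE+\bS)/\bS$ is flat and maps isomorphically onto the constant bundle $F^3L$. So every element of $F^3L$ lifts to a global flat section of $\bE_\C/\bS$. This proves (1).

For (2), let $\bE'$ be the quotient of $\bE$ by the kernel of $\bV\to\bV'$. Suppose that the induced map is zero, so that $H^0(Z,\bE')\to L$ is surjective. By (H2) and strictness, a generator of $F^4L$ lifts to a flat section lying in $F^4\bE'$ at every point. Hence the line $F^4\bE'=\C\Omega$ is flat on $Z$.

On the other hand, choose $\sigma\in F^3V$ with nonzero image $\sigma'$ in $V'_\C$. By Lemma~\ref{lem:big}, there is $v\in T_pP^\circ$ with $\nabla_v\Omega=\sigma$. Then $d\varphi(v)=0$, so $v$ is tangent to $Z$, and $\sigma'$ must be a multiple of $\Omega$ in $E'_\C$. This is impossible, since $\sigma'$ maps to zero in $L_\C$ and $\Omega$ does not.
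\end{proof}

\begin{lemma}\label{lem:faithful}
If $a\in R_\C$ satisfies $a\nu=0$, then $a=0$.
\end{lemma}

\begin{proof}
Since $\nu$ is rational, it is enough to show that $I=\{a\in R: a\nu=0\}$ is zero. We have $a\nu=0$ exactly when $a$ extends to a map of local systems $\bE\to\bV$ on $Z$. So $I$ is the intersection of $R$ with the image of
\[
H^0(Z,\Hom(\bE,\bV))\longrightarrow\End(V_b),
\]
where $p=(b,s)$. By (H2), $I$ is a sub-Hodge structure of $R$.

The natural map $\bV\to I^\vee\otimes\bV$ is therefore a morphism of variations on $B$, and it kills $\nu$. Its image $\bV'$ is a direct summand of the target by (H1), so $\nu$ induces zero in $H^1(Z,\bV')$. By Proposition~\ref{prop:leaf}(2), $\bV'=0$. This means that $I=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:span}}
By (H1), there is a projector $a\in R_\C$ with kernel $\bS+\overline\bS$. By Proposition~\ref{prop:leaf}(1) and its complex conjugate, $a\nu$ vanishes on $F^3L$ and on $\overline{F^3L}$. These span $L_\C$, so $a=0$ by Lemma~\ref{lem:faithful}. This is the first assertion.

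Suppose now that one fibre has very ample anticanonical bundle. Then so does a general fibre, and for this fibre $\bL$ is the vanishing cohomology of the smooth hyperplane sections. By Lefschetz theory its monodromy is absolutely irreducible \cite[\S5]{DeW}. In particular $\bL_\C$ is irreducible on $P^\circ$.

Let $a\in R_\C$ be a projector with kernel $\bS$, and suppose that $a\ne0$. Choose a countable field $k\subset\C$ with $a\in R\otimes k$. For each point $p$ of a small ball $\Delta\subset P^\circ$, Proposition~\ref{prop:leaf} gives a class $\nu_p$. The subspace $\ker(a\nu_p)\subset L_\C$ is defined over $k$ and contains $\varphi(p)$. It is a proper subspace by Lemma~\ref{lem:faithful}.

There are only countably many subspaces defined over $k$, so by Baire's theorem $\varphi(\Delta)$ lies in a single proper subspace. But the span of $\varphi(\Delta)$ is nonzero, and it is stable under monodromy by analytic continuation. This contradicts irreducibility. Hence $a=0$ and $S=V_\C$. \qed

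\section{Monodromy of FK3}\label{sec:mono}

In this section $h^{3,1}=1$, and we prove the three parts of Theorem~\ref{thm:mono}.

\begin{proof}[Proof of (1)]
If the period map is constant, then $S$ is a line, and Theorem~\ref{thm:span} gives $m=2$. So for $m\ge3$ its differential is nonzero on a dense subset of $B$.

The density argument is classical (see \cite{Og}). At a point of this subset, choose a disc and a generator $\sigma(t)$ of $H^{3,1}$ such that $\sigma'(0)$ has a nonzero $(2,2)$-component. There is a real class $w\in V_{\mathbb R}$, of type $(2,2)$ at $t=0$, with $q(w,\sigma'(0))\ne0$. Then $q(w,\sigma(t))$ has a simple zero at $t=0$. By Rouch\'e's theorem, for $v\in V$ close to $w$, the function $q(v,\sigma(t))$ has a zero close to $0$. At that point $v$ is a nonzero Hodge class.
\end{proof}

\begin{proof}[Proof of (2)]
The Hodge endomorphisms of a very general fibre of $\bV$ form a field $K$ \cite{Za}. By (H1), $K\subset R$, so $K$ acts on the whole variation. It acts on the line $F^3\bV$ through a fixed embedding $\iota\colon K\to\C$. Thus $S$ lies in the $\iota$-eigenspace. By Theorem~\ref{thm:span}, only $\iota$ and $\bar\iota$ occur in $V_\C$. Every embedding of $K$ occurs there, so $K$ is $\Q$ or imaginary quadratic.
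\end{proof}

\begin{proof}[Proof of (3)]
Now $S=V_\C$, so an element of $R_\C$ that kills $F^3\bV$ at every point is zero. This applies to the elements of Hodge type $(j,-j)$ with $j>0$. Hence $R$ has type $(0,0)$, and any $a\in R_\C$ acts on the line $F^3V_b$ by one of its eigenvalues $c$. By continuity $c$ does not depend on $b$, so $a-c=0$. Therefore $R=\Q$, and by (H1) the group $M$ acts absolutely irreducibly on $V$.

In particular $K=\Q$. By Zarhin's theorem \cite{Za}, the Mumford--Tate group of a very general fibre of $\bV(2)$ is then $\SO(V)$, and $M$ is normal in it by (H1). The group $\SO_2$ is not absolutely irreducible, so $m\ge3$. For $m\geq 3$, a proper connected normal subgroup of $\SO(V)$ is either trivial or, when $m=4$, a form of one of the two factors $\mathrm{SL}_2$. Neither is absolutely irreducible, so $M=\SO(V)$.
\end{proof}

\section{FK3 from abelian varieties}\label{sec:abelian}

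In this section $h^{3,1}=1$ and $m\ge3$, and we prove Theorem~\ref{thm:main} in this case. The main theorem of \cite{Mo} concerns cohomology of degree two, so we give the argument in full.

\subsection{The Kuga--Satake correspondence}
Since $V_b^\perp$ is algebraic, $V_b(2)$ is a submotive of $H^4(X_b)(2)$ for every $b$.

\begin{proposition}\label{prop:KS}
The map $\kappa_b$ is motivated for every $b\in B$.
\end{proposition}

\begin{proof}
Extend $\kappa$ by zero on $\bV^\perp$. By (M2) it is enough to treat one point. By Theorem~\ref{thm:mono}(1) we can choose $b$ so that $V_b$ contains a nonzero Hodge class $v$. Consider the motive
\[
N=V_b(2)\oplus\End(H^1(A_b)),
\]
with its monodromy action. The class $v$ is algebraic, and $\kappa(v)$ comes from an endomorphism of $A_b$ up to isogeny. So $u=(v,\kappa(v))\in N$ is motivated.

In a smooth projective family, the monodromy invariants are the image of the cohomology of a smooth compactification of the total space \cite{De}. They therefore form a submotive. Applying this to fibre products of $\cX$ and $A$, we see that the algebra $C\subset\End(N)$ of endomorphisms commuting with monodromy is a submotive. Its commutant $C'$ is a submotive as well, being the kernel of the commutator map $\End(N)\to\Hom(C,\End(N))$. By (H1) and the double commutant theorem, $C'$ is the span of the monodromy operators. Since $\kappa$ is flat, we obtain a submotive
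\[
C'u=\{(w,\kappa(w)):w\in V'\}\subset N,
\]
where $V'\subset V_b$ is the span of the monodromy orbit of $v$.

In particular $V'$ is a sub-Hodge structure of $V_b$, stable under monodromy. The orthogonal projector onto it is a Hodge class in $R$, so it is a Hodge endomorphism of every fibre of $\bV$. A very general fibre is irreducible, so $V'=V_b$. Thus the graph of $\kappa_b$ is a submotive of $N$, and $\kappa_b$ is motivated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Proposition~\ref{prop:KS}, $V$ is an abelian motive. The rest of the even cohomology of $X$ is algebraic. Since $X$ is rationally connected, $H^3(X)$ is supported on a divisor \cite{BS}. So it is a quotient of $H^1(W)(-1)$ for a smooth projective $W$, and hence abelian. By duality, so is $H^5(X)$. The assertion on Hodge classes follows from (M1).
\end{proof}

\subsection{The Galois representation}

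\begin{proof}[Proof of Theorem~\ref{thm:main}(1) when $m\ge3$]
We omit the Tate twist from the notation. Both $G_\ell$ and $\Hg$ act trivially on $V^\perp$, so we regard them as subgroups of $\SO(V)$. By Proposition~\ref{prop:KS} and (M1), the embedding
\[
\textstyle\bigwedge^\bullet V\otimes\Q_\ell\subset\End(H^1(A_b,\Q_\ell))
\]
is Galois equivariant over a large enough finitely generated field. By Faltings' theorem, $G_\ell$ is reductive and its invariants in $\bigwedge^\bullet V\otimes\Q_\ell$ are spanned by Hodge classes. The Hodge classes in $V$ are algebraic, so the Tate conjecture follows.

All Hodge classes in tensor constructions on $V$ are motivated by (M1), so $G_\ell\subset\Hg\otimes\Q_\ell$. For the other inclusion we work over $\overline\Q_\ell$ and use Theorem~\ref{thm:pink}. We have just seen that $\Hg$ fixes every $G_\ell$-invariant of $\bigwedge^\bullet V$. So it acts trivially on $V_0$. For $i\geq1$ it fixes the line $\det V_i$ pointwise, so it preserves $V_i$ and acts on it through $\SO(V_i)$. If $G_i=\GL(U_i)$, it also fixes the element of $\bigwedge^2V_i=\mathfrak{so}(V_i)$ that acts by $1$ on $U_i$ and by $-1$ on $U_i^\vee$, so it acts through $\GL(U_i)$. Hence $\Hg\subset\prod G_i=G_\ell$.
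\end{proof}

\subsection{Hyperk\"ahler manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Put $r=\dim T(X)$. The form $-q$ on $T(X)$ has signature $(2,r-2)$. Let $\Lambda$ be the even unimodular lattice of signature $(4,20)$. Since $24-r\ge3$, the Hasse--Minkowski theorem gives an isometric embedding $(T(X),-q)\subset\Lambda_\Q$. The orthogonal complement has signature $(2,22-r)$. Choose in it a primitive vector $w\in\Lambda$ of square $2n-2>0$.

Then $w^\perp$ is the K3$^{[n]}$ lattice, and $H^{3,1}(X)$ is a point of its period domain. By the surjectivity of the period map \cite{Hu}, this is the period of a manifold $Y$ of K3$^{[n]}$ type. The orthogonal of $T(X)$ in $w^\perp$ contains a vector of positive square, so $Y$ is projective \cite{Hu}. The transcendental part of $H^2(Y,\Q)$ is isomorphic to $T(X)(1)$ as a Hodge structure. Both are abelian motives, the first by \cite{AnK3}, so the isomorphism is motivated by (M1).
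\end{proof}

\section{Constant periods}\label{sec:constant}

Theorem~\ref{thm:span} allows a constant piece of $\bV$ only if it has no $(2,2)$-part. On such a piece, Hodge--Tate weights rule out Tate classes.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) when $m=2$]
Here $V=T(X)$, and $\Hg=\SO(V)$ is a one-dimensional torus. As before, $G_\ell\subset\SO(V)\otimes\Q_\ell$. Since $h^{3,1}\ne0$, the representation $H^4(X,\Q_\ell(2))$ has a nonzero Hodge--Tate weight, so the Galois image is infinite. Hence $G_\ell=\SO(V)\otimes\Q_\ell$. This group is reductive, and its space of invariants is $V^\perp\otimes\Q_\ell$, which is spanned by algebraic classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Take a complete family $\cX\to B$. If $H^1(X,T_X)=0$, we may take $B$ to be a point. By (H2), the invariants $V^M$ form a constant subvariation of $\bV$. The orthogonal projection onto it sends $S$ into $F^3V^M$. By Theorem~\ref{thm:span}, $V^M$ therefore has only the Hodge types $(3,1)$ and $(1,3)$. If the anticanonical bundle is very ample, then $V^M_\C=F^3V^M$, which forces $V^M=0$. When $B$ is a point this gives $h^{3,1}=0$, which is the last assertion.

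Let $J\subset H^4(X_b,\Q)$ be the space of monodromy invariants. It lies in $V^\perp\oplus V^M$, so $h^{2,2}(J)\le\dim V^\perp$. It is also the image of $H^4(\overline\cX,\Q)$, for a smooth projective compactification $\overline\cX$ of $\cX$ \cite{De}. Choose a finitely generated field $k$ over which the family and $\overline\cX$ are defined, and let $b$ be generic over $k$.

The Galois group of $k(b)=k(B)$ surjects onto the \'etale fundamental group of $B$ over $k$. So the Tate classes of $X_b$ lie in $J(2)\otimes\Q_\ell$. By the functoriality of the Hodge--Tate decomposition, the weight zero occurs in this representation with multiplicity $h^{2,2}(J)$. The space of Tate classes therefore has dimension at most $\dim V^\perp$. It contains $V^\perp\otimes\Q_\ell$, which is spanned by algebraic classes, so the two spaces are equal.
\end{proof}

\end{document}
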